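# EQUIVARIANT LOCALIZATION OVER SPEC ℤ AND APPLICATIONS IN NUMBER THEORY: CENTRAL VALUES OF DEDEKIND ZETA FUNCTIONS IN EVERY DEGREE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that for every $n\geq 3$ there are infinitely many number fields $K$ of degree $n$ with Galois group $S_n$ and $\zeta_K(1/2)<0$. At least $D^{1/4+1/(2n)-o(1)}$ of them have absolute discriminant at most $D$, even with finitely many completions prescribed. The cubic case is a theorem of Shankar, Södergren and Templier. We also prove non-vanishing at any other fixed point of the critical strip.

These results follow from an asymptotic formula, with a power saving, for the first moment of the zeta functions of the orders $\mathbb Z[z]/(f)$. Its setting is an analogue over $\operatorname{Spec}\mathbb Z$ of Butson's description of the three dimensional A model to $N/G$ on a curve, for $G=\mathrm{GL}_n$ and $N$ the sum of the adjoint and standard representations. The moment is the partition function of this model, and it localizes to terms indexed by the partitions of $n$.

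## CONTENTS

1. Introduction

Chapter 1. Local theory

2. The space of pairs and its orbital integrals
3. Localization on the enhanced nilpotent cone

Chapter 2. The partition function and Dedekind zeta functions

4. The partition function
5. The localization theorem
6. Applications to number fields

# 1. INTRODUCTION

Section 1.1 describes the problem, and Section 1.2 describes the gauge theory that parallels its solution. Section 1.3 credits the earlier ideas entering the proof. The results are stated in Section 1.4.

## 1.1. Background: Central values in families of number fields.

An *$S_n$-field* is a number field of degree $n$ whose Galois closure has group $S_n$. Dedekind zeta functions can vanish at $1/2$ [Arm72]. For $S_n$-fields no root number forces this, and it is expected never to happen. The generalized Riemann hypothesis gives $\zeta_K(1/2)\leq0$. The basic unconditional question is whether $\zeta_K(1/2)<0$, or just $\zeta_K(1/2)\neq 0$, for infinitely many $S_n$-fields.

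For $n=2$ this follows from the first moment of quadratic $L$-functions [Jut81, GH85], and non-vanishing holds for a positive proportion [Sou00]. For $n=3$ it is the main theorem of Shankar, Södergren and Templier [SST21], whose proof uses the parametrization of cubic rings by binary cubic forms. This is the closest earlier result. We know of no unconditional answer for any $n\geq4$. The zero density estimates of [LTZ24] apply in all degrees, but concern points near the line $\operatorname{Re}s=1$.

One can produce $S_n$-fields from polynomials $z^n+a_1z^{n-1}+\dots+a_n$ with $|a_i|\leq T^i$. The approximate functional equation then has length about $T^{n(n-1)/2}$, which for large $n$ far exceeds the range of every coefficient. Our argument does not use it.

## 1.2. Motivation: The three dimensional A model to $N/G$.

Following [BFN18], Butson [But20] builds the gauge theory with target $Y=N/G$ from the map $Y_{\mathcal O}\to Y_{\mathcal K}$ between its spaces of arcs and loops. We take the fibre products in (1) below from that account, and its principles (2) and (3) have parallels in our proof. All three translate into arithmetic by replacing sheaves with functions, in the spirit of [BZSV24].

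(1) *Factorization.* Fibre products $Y_{\mathcal O}\times_{Y_{\mathcal K}}\mathcal W$ factorize over the points of the curve [But20, Section 8.2], so counting their points gives Euler products. For our $(G,N)$, a polynomial $f$ defines a point of $Y$, and the Euler product is the zeta function of $\mathbb Z[z]/(f)$.

(2) *Independence of polarization.* The theory should depend on $T^\vee N$ and not on its Lagrangian splitting [But20, Corollary 1.4.4]. For functions this is Poisson summation, which we apply separately to the two summands of $N$.

(3) *Localization.* Equivariant factorization homology is determined by fixed points [But20, Theorem 1.3.1]. Our torus dilates the adjoint summand. The terms that survive are indexed by partitions of $n$, which are the fixed points on the resolved Higgs branch $\mathrm{Hilb}^n(\mathbb C^2)$.

*Warning* 1.2.1. These principles parallel the steps of the proof, but no theorem of [But20] is an input. In particular, the torus there acts on spacetime and ours acts on the target. The arithmetic statements are proved directly below.

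## 1.3. Review of related methods.

Zeta functions of orders were related to orbital integrals by Yun [Yun13]. The corresponding identification of the fibre products in (1) with Hilbert schemes is due to Garner and Kivinen [GK23]. The individual local factors are intricate [KT23, Obl26], and we will need only their averages and an upper bound.

Our global integral is a Lie algebra form of the trace formula of Jacquet and Zagier [JZ87], studied for $\mathrm{GL}_n$ by Yang [Yan20]. Poisson summation over characteristic polynomials was proposed in [FLN10] and carried out for $\mathrm{GL}_2$ in [Alt15]. The orbit by orbit analysis of distributions on pairs of a matrix and a vector goes back to Bernstein [Ber84]. The nilpotent orbits of pairs are classified in [AH08], and those indexed by Frobenius coordinates appear for $D$-modules in [BB21]. Our passage from polynomials to fields follows ideas of [Sch95, EV06].

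## 1.4. Overview of results.

Throughout, $n\geq3$ and $\nu=n(n-1)/2$.

*Theorem* 1.4.1. Let $0<\operatorname{Re}s_0<1$ and put $\theta=\max(\operatorname{Re}s_0,\,1-\operatorname{Re}s_0)$. For each $v$ in a finite set of places of $\mathbb Q$, fix an étale $\mathbb Q_v$-algebra $E_v$ of degree $n$. For every $\varepsilon>0$ and all sufficiently large $D$, there are at least
$$D^{\,\theta\left(\frac12+\frac1n\right)-\varepsilon}$$
non-isomorphic $S_n$-fields $K$ with $|\operatorname{disc}K|\leq D$ and $K\otimes\mathbb Q_v\cong E_v$ for these $v$, such that
$$\operatorname{ord}_{s_0}\zeta_K\leq\operatorname{ord}_{s_0}\zeta .$$
If $s_0$ is real, these fields can be chosen with $\zeta_K(s_0)<0$.

At $s_0=1/2$ this answers the question of Section 1.1 in every degree and signature. We do not obtain a positive proportion. Our count is essentially the square root of the lower bound $D^{1/2+1/n}$ for monogenic $S_n$-fields in [BSW22], and for $n=3$ the count in [SST21] is larger than ours.

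Let $\mathcal P$ be the affine space of monic polynomials of degree $n$. Put $f_T(z)=T^{-n}f(Tz)$, so that $f_T$ has coefficients $a_i/T^i$. For irreducible $f\in\mathcal P(\mathbb Z)$ and an integer $M\geq 1$, define
$$\zeta_f^M(s)=\sum_{\mathfrak a}\,[\mathbb Z[z]/(f):\mathfrak a]^{-s},$$
the sum over ideals of finite index prime to $M$. It continues to $\operatorname{Re}s>0$ by Lemma 2.2.5. We write $\zeta^M$ for the Riemann zeta function without its factors at the primes dividing $M$.

*Theorem* 1.4.2. Let $\mathcal F\subset\mathcal P(\mathbb Z)$ be a residue class modulo $M$ whose members are irreducible modulo some prime dividing $M$. Let $h\in C_c^\infty(\mathcal P(\mathbb R))$. There is a constant $B$ such that
$$\sum_{f\in\mathcal F}h(f_T)\,\zeta_f^M(\tfrac12)=T^{n+\nu}\Big(A\log T+B+O\big(T^{-\frac{n-2}{2}+\varepsilon}\big)\Big)$$
for every $\varepsilon>0$, where
$$A=\frac{\nu}{M^{n}}\prod_{\ell\mid M}\Big(1-\frac1\ell\Big)\cdot\zeta^M(\tfrac12)\prod_{k=3}^n\zeta^M(\tfrac k2)\cdot\int h(f)\,df .$$

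1.4.1. *Overview of Chapter 1.* Section 2 writes the local zeta functions as orbital integrals, and bounds and averages them. Section 3 finds the possible homogeneity degrees of equivariant distributions on nilpotent pairs.

1.4.2. *Overview of Chapter 2.* Section 4 continues the moment analytically and evaluates its leading term for $\operatorname{Re}s>2$. Section 5 proves that, up to a negligible error, the moment satisfies a linear recurrence under $T\mapsto pT$ for all $s$. The recurrence carries the leading term into the critical strip. Section 6 deduces the two theorems.

## 1.5. Conventions.

We write $\sigma=\operatorname{Re}s$ and $\zeta_p(s)=(1-p^{-s})^{-1}$. Let $\mathbb A$ be the adeles of $\mathbb Q$ and $\psi$ the standard character of $\mathbb A/\mathbb Q$. Additive measures are Lebesgue measure on $\mathbb R$ and give $\mathbb Z_p$ volume one. The measure $d^\times y$ is $dy/|y|$ on $\mathbb R^\times$ and gives $\mathbb Z_p^\times$ volume one. We write $\mathcal S$ for Schwartz–Bruhat functions.

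Put $G=\mathrm{GL}_n$. Let $U_\infty=\mathrm O(n)$ and $U_p=G(\mathbb Z_p)$, with probability measures $dk$. The Haar measure on $G(\mathbb Q_p)$ gives $U_p$ volume one.

# Chapter 1
# Local theory

## 2. The space of pairs and its orbital integrals

In Section 2.1 we describe an open part of the stack $N/G$. In Section 2.2 we compute with the integrals over its points.

### 2.1. Cyclic pairs.

*Definition* 2.1.1. Let $N$ be the space of pairs $x=(X,u)$ of an $n\times n$ matrix and a column vector, with the action $g(X,u)=(gXg^{-1},gu)$. Let $\kappa(x)$ be the matrix with columns $u,Xu,\dots,X^{n-1}u$. The pair is *cyclic* if $\kappa(x)$ is invertible, and $N^\circ$ denotes the open set of cyclic pairs.

*Example* 2.1.2. For $f\in\mathcal P$, let $C_f$ be the matrix of multiplication by $z$ modulo $f$ in the basis $1,z,\dots,z^{n-1}$. Put $x_f=(C_f,e_1)$. Then $\kappa(gx_f)=g$, and a cyclic pair $x$ with characteristic polynomial $f$ equals $\kappa(x)x_f$. Thus
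$$G\times\mathcal P\xrightarrow{\ \cong\ }N^\circ,\qquad (g,f)\mapsto gx_f$$
is an isomorphism over $\mathbb Z$.

### 2.2. Orbital integrals.

*Definition* 2.2.1. For a place $v$ and $\varphi\in\mathcal S(N(\mathbb Q_v))$, put
$$Z_v(f,\varphi,s)=\int_{G(\mathbb Q_v)}\varphi(gx_f)\,|\det g|^s\,dg,\qquad W_v(\varphi,s)=\int_{\mathcal P(\mathbb Q_v)}Z_v(f,\varphi,s)\,df .$$
We write $\mathbf 1_p$ for the characteristic function of $N(\mathbb Z_p)$.

For $y\in\mathbb G_m^n$ and an upper triangular matrix $m$, put
$$x(y,m)=\Big(m+\sum_{j=2}^ny_jE_{j,j-1},\ y_1e_1\Big).$$
Let $m'$ denote rows $2,\dots,n$ of $m$.

*Proposition* 2.2.2. Given $y$, $m'$ and $f$, exactly one first row of $m$ gives $x(y,m)$ the characteristic polynomial $f$. Call the resulting pair $x(y,m';f)$. For a suitable Haar measure on $G(\mathbb R)$, fixed from now on, we have
$$Z_v(f,\varphi,s)=\int\varphi\big(k\,x(y,m';f)\big)\,|y_1|^{ns}\prod_{j=2}^n|y_j|^{(n+1-j)(s-1)}\,dk\,d^\times y\,dm', \tag{2.2.1}$$
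$$W_v(\varphi,s)=\int\varphi\big(k\,x(y,m)\big)\prod_{j=1}^n|y_j|^{(n+1-j)s}\,dk\,d^\times y\,dm, \tag{2.2.2}$$
whenever the right sides converge absolutely.

*Proof.* Let $B\subset G$ be the upper triangular group, with right invariant volume form $d_rb$. The Iwasawa decomposition $g=kb$ gives $dg=dk\,d_rb$.

A pair $x$ has $\kappa(x)\in B$ exactly when $x=x(y,m)$ for some $y$ and $m$. The diagonal entries of $\kappa(x)$ are then $y_1\cdots y_i$. So the equation $bx_f=x(y,m)$ defines an isomorphism over $\mathbb Z$ between the coordinates $(b,f)$ and $(y,m)$, with $\det b=\prod_j y_j^{n+1-j}$.

The volume forms $d_rb\wedge df$ and $d^\times y\wedge dm$ vanish nowhere, so their ratio is a monomial in $y$ up to sign. A diagonal matrix $a$ acting on the left multiplies both forms by $\prod_{i<j}a_i/a_j$. The diagonal torus acts transitively on the $y$ coordinates, so the ratio is $\pm1$. At a prime $p$, both normalized measures give $B(\mathbb Z_p)\times\mathcal P(\mathbb Z_p)$ volume one. This proves (2.2.2).

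Let $X$ be the matrix of $x(y,m)$, and let $r_j$ be the characteristic polynomial of its lower right block of size $n-j$. Expansion along the first row gives
$$\det(z-X)=z\,r_1(z)-\sum_{j=1}^n m_{1j}\,y_2\cdots y_j\,r_j(z).$$
Each $r_j$ is monic of degree $n-j$ and does not involve the first row. Hence the map from the first row to $f$ is an affine bijection, with Jacobian $\pm\prod_{j\geq2}y_j^{n+1-j}$. We may therefore use $(y,m',f)$ as coordinates. Dividing the equality of volume forms by $df$ gives (2.2.1) on every fibre. $\square$

*Corollary* 2.2.3.

(1) For $\sigma>1$, the integral $Z_v(f,\varphi,s)$ converges absolutely and is continuous in $f$. For finite $v$ it has compact support in $f$. For $v=\infty$ and each $c>0$, there is a continuous seminorm on $\mathcal S(N(\mathbb R))$ with
$$Z_\infty(f,|\varphi|,\sigma)\leq\|\varphi\|_{c,\sigma}(1+\|f\|)^{-c}.$$

(2) The integral $W_v(\varphi,s)$ converges absolutely and is holomorphic for $\sigma>0$.

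(3) We have $Z_p(f,\mathbf 1_p,\sigma)\leq\zeta_p(\sigma-1)^n$ for $\sigma>1$, and $W_p(\mathbf 1_p,s)=\prod_{k=1}^n\zeta_p(ks)$.

*Proof.* In (2.2.1), replace $|\varphi|$ by its supremum over $k$ and over the first row of $m$. This majorant is independent of $f$. It is rapidly decreasing, or bounded with compact support, in $(y,m')$. All exponents of the $|y_j|$ have positive real part when $\sigma>1$, so dominated convergence gives convergence and continuity.

The coefficients of $f$ are polynomials in the entries of $X$, which gives the statements on support and decay. Part (2) follows from (2.2.2). For (3), the variables $y$, $m$ and $m'$ are restricted to be integral, and we sum geometric series. $\square$

*Example* 2.2.4. Let $f\in\mathcal P(\mathbb Z_p)$ and $R=\mathbb Z_p[z]/(f)=\mathbb Z_p^n$. We have $gx_f\in N(\mathbb Z_p)$ exactly when the lattice $\Lambda=g^{-1}R$ is $z$-stable and contains $1$. In that case $R\subset\Lambda$ and $|\det g|=[\Lambda:R]^{-1}$. For $Y=N/G$, these lattices are the points of the fibre product
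$$Y(\mathbb Z_p)\times_{Y(\mathbb Q_p)}\{x_f\}.$$

The coefficient of $z^{n-1}$ in a product is a perfect $R$-invariant pairing on $R$. Taking dual lattices is therefore an index-preserving bijection from these $\Lambda$ to the ideals of finite index in $R$. Hence
$$Z_p(f,\mathbf 1_p,s)=\sum_{\mathfrak a\subset R}[R:\mathfrak a]^{-s}.$$
For $f\notin\mathcal P(\mathbb Z_p)$ the integral is zero.

*Lemma* 2.2.5. Let $f\in\mathcal P(\mathbb Z)$ be irreducible and $K=\mathbb Q[z]/(f)$. Then $\zeta_f^M=u_f\,\zeta_K$, where $u_f$ is holomorphic for $\sigma>0$ and positive for real $s>0$.

*Proof.* The Euler factors agree for $p\nmid M\operatorname{disc}f$. It remains to show that the series in Example 2.2.4 converges for $\sigma>0$.

Let $\mathcal O$ be the maximal order of $R\otimes\mathbb Q_p$, and choose $c$ with $p^c\mathcal O\subset R$. Then $p^c\mathfrak a\mathcal O\subset\mathfrak a\subset\mathfrak a\mathcal O$. So the map $\mathfrak a\mapsto\mathfrak a\mathcal O$ has fibres of bounded size and changes the index by a bounded factor. The series for $\mathcal O$ converges for $\sigma>0$, and hence so does the series for $R$. $\square$

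## 3. Localization on the enhanced nilpotent cone

Fix a prime $p$, and let $\mathcal E\subset N(\mathbb Q_p)$ be the closed set of pairs whose matrix is nilpotent. In Section 3.1 we describe its orbits. In Section 3.2 we show that only those indexed by partitions can carry the distributions we need.

### 3.1. Orbits and partitions.

We write the boxes of a partition $\lambda$ of $n$ as $(r,c)$, with rows and columns numbered from $0$.

*Definition* 3.1.1. The *exponent* of $\lambda$ is
$$e_\lambda(s)=n+\nu+\sum_{(r,c)\in\lambda}\big(sr+(1-s)c\big).$$
The single column has exponent $e_+(s)=n+\nu+\nu s$, and the single row has exponent $e_-(s)=e_+(1-s)$. We call all other partitions *intermediate*.

*Remark* 3.1.2. The sum over boxes is the weight of the tautological line bundle at the fixed point $\lambda\in\mathrm{Hilb}^n(\mathbb C^2)$, with equivariant parameters $s$ and $1-s$.

*Lemma* 3.1.3. If $\lambda$ is intermediate and $\sigma\geq1/2$, then $\operatorname{Re}e_\lambda(s)\leq e_+(\sigma)-\sigma(n-2)$.

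*Proof.* We have $\sigma r+(1-\sigma)c\leq\sigma(r+c)$, and $\sum(r+c)$ counts the pairs of boxes that share a row or a column. It suffices to find $n-2$ pairs that share neither. Pair $(0,c)$ with $(1,0)$ for $c\geq1$. Pair $(r,0)$ with $(0,1)$ for $r\geq2$. Pair $(r,c)$ with $(0,0)$ for $r,c\geq1$. $\square$

*Example* 3.1.4. Let $\lambda$ have Frobenius coordinates $a_1>a_2>\dots\geq0$ and $b_1>b_2>\dots\geq0$. Let $V_i$ have basis $v_{i,d}$ for $-b_i\leq d\leq a_i$, and identify $\bigoplus V_i$ with $\mathbb Q_p^n$. Put
$$Xv_{i,d}=v_{i,d+1}\quad(d<a_i),\qquad Xv_{i,a_i}=0,\qquad u=\sum_iv_{i,0}.$$
Let $O_\lambda$ be the orbit of $(X,u)$. Concretely, $v_{i,d}$ corresponds to the box with $\min(r,c)=i-1$ and $c-r=d$. We call $d$ its degree.

*Lemma* 3.1.5. The group $G(\mathbb Q_p)$ has finitely many orbits on $\mathcal E$, and each is stable under $(X,u)\mapsto(tX,u)$ for $t\in\mathbb Q_p^\times$. Every orbit is either some $O_\lambda$ or is *degenerate*, meaning that $u$ has zero component in some block of some Jordan decomposition for $X$.

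*Proof.* Choose Jordan blocks $V_i$ and write $u=\sum u_i$. A nonzero element of $\mathbb Q_p[z]/(z^m)$ is a power of $z$ times a unit. So if $u_i\neq0$, the block $V_i$ has a Jordan basis $v_{i,d}$, with $-b_i\leq d\leq a_i$, such that $u_i=v_{i,0}$. This leaves finitely many normal forms.

Number the Jordan bases of the remaining blocks by consecutive degrees as well. Multiplication by $t^d$ in degree $d$ then carries $(X,u)$ to $(tX,u)$.

Suppose the orbit is not degenerate. If $a_i\geq a_j$ and $b_i\leq b_j$ for some $i\neq j$, there is a map $\pi:V_i\to V_j$ commuting with $X$ and sending $u_i$ to $u_j$. The automorphism $1-\pi$ removes the component $u_j$, a contradiction. Hence the blocks can be ordered so that both $(a_i)$ and $(b_i)$ strictly decrease. $\square$

### 3.2. Equivariant distributions.

We use the following standard form of Frobenius reciprocity [BZ76, §§1–2]. Let $H$ be the group of $\mathbb Q_p$-points of an algebraic group acting linearly on a finite dimensional space. Let $O$ be an orbit, which is a locally closed submanifold, and let $\chi$ be a character of $H$. The functionals $\mu$ on $C_c^\infty(O)$ satisfying $\mu(\phi\circ h)=\chi(h)\mu(\phi)$ form a space of dimension at most one. If this space is nonzero, then
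$$\chi(h)=|\det(h\mid T_xO)|^{-1}\quad\text{whenever $h$ fixes }x\in O. \tag{3.2.1}$$

Define the dilation operator on functions on $N(\mathbb Q_p)$, or on $\mathcal E$, by
$$\Delta\phi(X,u)=p^{n^2}\phi(p^{-1}X,u).$$

*Proposition* 3.2.1. Let $\sigma>1$. Let $\mu$ be a functional on $C_c^\infty(\mathcal E)$ with $\mu(\phi\circ g)=|\det g|^{-s}\mu(\phi)$ for all $g\in G(\mathbb Q_p)$. Then
$$\mu\circ\prod_{\lambda\vdash n}\big(\Delta-p^{e_\lambda(s)}\big)=0 .$$

*Proof.* Filter $\mathcal E$ by closed unions of orbits, adding one orbit at a time. This filters the space of such functionals by support. The filtration is stable under dilation, and each graded piece embeds in the equivariant functionals on one orbit. It suffices to show that degenerate orbits carry none, and that $\Delta$ acts by $p^{e_\lambda(s)}$ on those carried by $O_\lambda$.

Let $\mu\neq0$ be an equivariant functional on the orbit $O$ of $x=(X,u)$. Let $(g,t)\in G(\mathbb Q_p)\times\mathbb Q_p^\times$ act by $(X,u)\mapsto(tgXg^{-1},gu)$. By uniqueness, $\mu$ transforms under a character $|\det g|^{-s}\omega(t)$ of this larger group.

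Let $\mathfrak z$ be the algebra of matrices commuting with $X$. There is an exact sequence
$$0\to\mathfrak zu\to T_xO\to[\mathfrak{gl}_n,X]\to0 .$$
The last term has the symplectic form $([P,X],[Q,X])\mapsto\operatorname{tr}(X[P,Q])$. An element $(g,t)$ fixing $x$ multiplies this form by $t$. Writing $2\delta=n^2-\dim\mathfrak z$, condition (3.2.1) becomes
$$\omega(t)=|\det g|^{s}\,|t|^{-\delta}\,|\det(g\mid\mathfrak zu)|^{-1}. \tag{3.2.2}$$

Suppose $O$ is degenerate, with $u_i=0$. Take $t=1$, and let $g$ be multiplication by $p$ on $V_i$ and the identity on the other blocks. Then (3.2.2) gives $\sigma\dim V_i=\dim(\mathfrak zu\cap V_i)$, which contradicts $\sigma>1$.

Now let $x$ be the pair of Example 3.1.4. We claim that $\mathfrak zu$ is the span of the basis vectors of degree $d\geq0$. It contains them, since $\mathfrak z$ contains $X$ and the projections to the blocks. Conversely, a map $V_j\to V_i$ commuting with $X$ sends $v_{j,0}$ into $X^{b_j}V_i\cap\ker X^{a_j+1}$. If $j\leq i$, the first condition forces degree at least $0$. If $j\geq i$, the second does.

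Put $d_+=\sum_i\binom{a_i+1}2$ and $d_-=\sum_i\binom{b_i+1}2$. Let $g$ act by $t^{-d}$ in degree $d$, so that $(g,t)$ fixes $x$. Then $\det g=t^{d_--d_+}$ and $\det(g\mid\mathfrak zu)=t^{-d_+}$. Therefore
$$\omega(t)=|t|^{(1-s)d_++sd_--\delta}.$$
Since $\dim\mathfrak z=\sum_i(2i-1)\dim V_i$, we have
$$n^2-\delta=n+\nu+\sum_{(r,c)\in\lambda}\min(r,c).$$
Finally,
$$\min(r,c)+(1-s)\max(c-r,0)+s\max(r-c,0)=sr+(1-s)c .$$
Summing over boxes gives $p^{n^2}\omega(p^{-1})=p^{e_\lambda(s)}$, as required. $\square$

# Chapter 2
# The partition function and Dedekind zeta functions

## 4. The partition function

In Section 4.1 we assemble the local integrals and find the leading term in the region of absolute convergence. In Section 4.2 we change polarization in the vector variable, which gives the analytic continuation.

### 4.1. Definition and leading term.

*Definition* 4.1.1. A *test function* is a product $\varphi=\prod_v\varphi_v$ with $\varphi_v\in\mathcal S(N(\mathbb Q_v))$, and with $\varphi_p=\mathbf 1_p$ outside a finite set $S$ of primes. It is *elliptic* if, for some prime $\ell$, every pair in the support of $\varphi_\ell$ has characteristic polynomial irreducible over $\mathbb Q_\ell$. For elliptic $\varphi$, put
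$$Z(f,\varphi,s)=\prod_vZ_v(f,\varphi_v,s),\qquad I(\varphi,s)=\sum_{f\in\mathcal P(\mathbb Q)}Z(f,\varphi,s),$$
$$W(\varphi,s)=\prod_{k=1}^n\zeta^S(ks)\prod_{v\in S\cup\{\infty\}}W_v(\varphi_v,s).$$
Here $\zeta^S$ omits the Euler factors at $S$. We call $I$ the *partition function*. By Corollary 2.2.3, $W$ is meromorphic for $\sigma>0$.

For $T\geq1$, let $\varphi^T$ be obtained from $\varphi$ by replacing $\varphi_\infty(X,u)$ with $\varphi_\infty(X/T,u)$. Since $(C_f/T,e_1)=\operatorname{diag}(1,T^{-1},\dots,T^{1-n})\,x_{f_T}$, we have
$$Z_\infty(f,\varphi^T_\infty,s)=T^{\nu s}Z_\infty(f_T,\varphi_\infty,s). \tag{4.1.1}$$

*Proposition* 4.1.2. Let $\varphi$ be elliptic and $\sigma>2$. With the finite components fixed, $\sum_fZ(f,|\varphi|,\sigma)$ is bounded by a continuous seminorm of $\varphi_\infty$. Moreover,
$$\lim_{T\to\infty}T^{-e_+(s)}I(\varphi^T,s)=W(\varphi,s).$$

*Proof.* By Example 2.2.4 and Corollary 2.2.3(3), we have $Z_p(f,\mathbf 1_p,s)=1+O(p^{1-\sigma})$ uniformly on $\mathcal P(\mathbb Z_p)$. Hence $Z_{\rm fin}(f)=\prod_pZ_p(f,\varphi_p,s)$ converges uniformly to a continuous, compactly supported function on the finite adelic points of $\mathcal P$. Its integral is $\prod_pW_p(\varphi_p,s)$. The same holds with $|\varphi|$ and $\sigma$ in place of $\varphi$ and $s$.

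The rational points of the support lie in a lattice, so Corollary 2.2.3(1) gives the seminorm bound. By (4.1.1),
$$T^{-e_+(s)}I(\varphi^T,s)=T^{-n-\nu}\sum_fZ_\infty(f_T,\varphi_\infty,s)\,Z_{\rm fin}(f).$$
The map $f\mapsto f_T$ has Jacobian $T^{-n-\nu}$. If $Z_{\rm fin}$ is replaced by a locally constant function of compact support, the right side becomes a finite combination of Riemann sums of a continuous, rapidly decreasing function. It then converges to the product of the two integrals. Uniform approximation of $Z_{\rm fin}$, with supports in a fixed compact set, gives the limit in general. $\square$

*Remark* 4.1.3. Ellipticity ensures that only irreducible $f$ contribute. For such $f$, the rational pairs with characteristic polynomial $f$ and $u\neq0$ form one free $G(\mathbb Q)$-orbit. Let $\Theta_f(g,\varphi)$ be the sum of $\varphi(gx)$ over this orbit. For $\sigma>2$, unfolding gives
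$$Z(f,\varphi,s)=\int_{G(\mathbb A)/G(\mathbb Q)}\Theta_f(g,\varphi)\,|\det g|^s\,dg, \tag{4.1.2}$$
$$I(\varphi,s)=\int_{G(\mathbb A)/G(\mathbb Q)}\ \sum_{u\in\mathbb Q^n\setminus0}\ \sum_{X\in\mathfrak{gl}_n(\mathbb Q)}\varphi\big(g(X,u)\big)\,|\det g|^s\,dg. \tag{4.1.3}$$

### 4.2. Change of polarization in the vector variable.

Define
$$\varphi'(X,w)=\int\varphi(X^t,u)\,\psi(u^tw)\,du.$$
This operation preserves elliptic test functions and commutes with $\varphi\mapsto\varphi^T$. Put $\eta(s)=(1-2^{-ns})(1-2^{n(1-s)})$, which has no zeros in $0<\sigma<1$.

*Proposition* 4.2.1. Let $\varphi$ be elliptic.

(1) Each $\eta(s)Z(f,\varphi,s)$ is entire, and their sum $\eta(s)I(\varphi,s)$ converges locally uniformly. On a compact set of $s$, with the finite components fixed, the sum is bounded by a continuous seminorm of $\varphi_\infty$.

(2) We have $I(\varphi,s)=I(\varphi',1-s)$.

(3) If $\varphi_\infty$ has compact support, then $\eta(s)Z(f,\varphi^T,s)\ll_{\varphi,\varepsilon}T^{\nu+\varepsilon}$, uniformly in $f$ and in $0\leq\sigma\leq1$.

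*Proof.* Let $\tau$ replace $\varphi_\infty(X,u)$ by $\varphi_\infty(X,2u)$, and put $\xi=(1-\tau)(1-2^n\tau)\varphi$. The operator $\tau$ is translation by a central element of $G(\mathbb R)$, so it multiplies $Z(f,\varphi,s)$ by $2^{-ns}$. Also $(\tau\varphi)'=2^{-n}\tau^{-1}\varphi'$. Hence, for $\sigma>2$,
$$Z(f,\xi,s)=\eta(s)Z(f,\varphi,s),\qquad Z(f,\xi',s)=\eta^*(s)Z(f,\varphi',s),$$
where $\eta^*(s)=(1-2^{n(s-1)})(1-2^{ns})$. Note that $\eta^*(1-s)=\eta(s)$.

By construction, $\xi(X,0)=\xi'(X,0)=0$ for all $X$. Poisson summation in $u$ therefore gives, for irreducible $f$,
$$\Theta_f(g,\xi)=|\det g|^{-1}\Theta_f(g^{-t},\xi').$$
Split (4.1.2) at $|\det g|=1$ and substitute $g\mapsto g^{-t}$ in one half. We obtain
$$Z(f,\xi,s)=\int_{|\det g|\geq1}\Big(\Theta_f(g,\xi)|\det g|^s+\Theta_f(g,\xi')|\det g|^{1-s}\Big)dg .$$
For $c>1$ and $1-c\leq\sigma\leq c$, the integral of the absolute value of the integrand is at most
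$$Z(f,|\xi|,c)+Z(f,|\xi'|,c). \tag{4.2.1}$$
Taking $c$ large and using Proposition 4.1.2 proves (1). For $\sigma<-1$, the same computation shows that the displayed integral equals $Z(f,\xi',1-s)$. This proves (2).

For (3), apply (4.2.1) to $\varphi^T$ with $c=1+\delta$, where $\delta>0$ is small. The polynomials that occur have bounded denominators, and $f_T$ is bounded. So $\operatorname{disc}f$ has bounded denominator and nonzero numerator of size $O(T^{2\nu})$. We bound the local factors as follows.

- The archimedean factor is $O(T^{\nu(1+\delta)})$, by (4.1.1) and Corollary 2.2.3(1).
- The factors at $S$ are bounded, by Corollary 2.2.3(1).
- At a prime $p\notin S$ not dividing $\operatorname{disc}f$, the ring $\mathbb Z_p[z]/(f)$ is a maximal order. By Example 2.2.4, these factors have product at most $\zeta(1+\delta)^n$.
- Each remaining factor is at most $\zeta_2(\delta)^n$, by Corollary 2.2.3(3). There are $o(\log T)$ of them, so their product is $O(T^\delta)$.

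Taking $\delta$ small enough proves (3). $\square$

## 5. The localization theorem

In Section 5.1 we change polarization in the matrix variable and apply Proposition 3.2.1. In Section 5.2 we solve the resulting recurrence.

### 5.1. Change of polarization in the matrix variable.

Define, locally and globally,
$$\widehat\varphi(X,u)=\int\varphi(X_1,u)\,\psi(\operatorname{tr}X_1X)\,dX_1 .$$
This transform commutes with the action of $G$ and fixes $\mathbf 1_p$.

Fix the finite components of an elliptic test function. By Dirichlet's theorem, choose a prime $p\notin S$ so close to $1$ in $\mathbb Z_\ell$, for each $\ell\in S$, that $\varphi_\ell(pX,u)=\varphi_\ell(X,u)$. This equality then holds for every prime $\ell\neq p$. Define entire functions $c_j(s)$ by the polynomial identity
$$\prod_{\lambda\vdash n}\big(\mathsf S-p^{e_\lambda(s)}\big)=\sum_jc_j(s)\,\mathsf S^j .$$

*Proposition* 5.1.1. There is $r>0$, depending only on the finite components, such that if $\widehat\varphi_\infty(X,u)=0$ for $\|X\|\geq r$, then
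$$\sum_jc_j(s)\,I(\varphi^{p^j},s)=0 .$$

*Proof.* By Proposition 4.2.1(1), we may assume $\sigma>2$. Let $\Omega\subset N(\mathbb Q_p)$ be the set of pairs whose characteristic polynomial lies in $\mathcal P(\mathbb Z_p)$. It is open, $G(\mathbb Q_p)$-stable, and contains $\mathcal E$.

For $\phi\in C_c^\infty(\Omega)$, let $\mu(\phi)$ be the value of $I(\cdot,s)$ on the test function obtained from $\varphi$ by replacing $\widehat\varphi_p$ with $\phi$. Then $\mu(\phi\circ g)=|\det g|^{-s}\mu(\phi)$.

Apply Poisson summation to the sum over $X$ in (4.1.3). In any nonzero term of the transformed sum, the characteristic polynomial of $X$ is integral at all primes outside $S$, including $p$. Its denominators at $S$ divide an integer $L$ determined by the supports of the $\widehat\varphi_\ell$. Choose $r$ so small that a real matrix of norm less than $r$ has all non-leading characteristic coefficients less than $1/L$ in absolute value. These coefficients must then vanish, so $X$ is nilpotent.

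It follows that $\mu(\phi)=0$ whenever $\phi$ vanishes on $\mathcal E$. Restriction $C_c^\infty(\Omega)\to C_c^\infty(\mathcal E)$ is surjective, so $\mu$ descends to a functional to which Proposition 3.2.1 applies.

Finally, the sum in (4.1.3) is unchanged by the rational substitution $X\mapsto p^jX$. Apply this substitution to $\varphi^{p^j}$. It restores $\varphi_\infty$, and it preserves $\varphi_\ell$ for $\ell\neq p$. At $p$ it produces $\mathbf 1_p(p^jX,u)$, whose transform is $\Delta^j\mathbf 1_p\in C_c^\infty(\Omega)$. Thus
$$I(\varphi^{p^j},s)=\mu(\Delta^j\mathbf 1_p),$$
and Proposition 3.2.1 gives the result. $\square$

### 5.2. The asymptotic formula.

*Theorem* 5.2.1. Let $\varphi$ be elliptic. Let $C$ be a compact subset of $0<\sigma<1$ containing no pole of $W(\varphi,s)$ or of $W(\varphi',1-s)$. Suppose $E>\operatorname{Re}e_\lambda(s)$ for all $s\in C$ and all intermediate $\lambda$. Then, uniformly for $s\in C$ and $T\geq1$,
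$$I(\varphi^T,s)=W(\varphi,s)\,T^{e_+(s)}+W(\varphi',1-s)\,T^{e_-(s)}+O(T^E).$$

*Proof.* Let $\mathsf S$ act on functions of $T$ by $\mathsf SF(T)=F(pT)$. Put
$$\alpha=p^{e_+(s)},\qquad\beta=p^{e_-(s)},\qquad Q(\mathsf S)=\prod_{\lambda\text{ intermediate}}\big(\mathsf S-p^{e_\lambda(s)}\big),$$
and let $J(T,s)=\eta(s)I(\varphi^T,s)$, which is entire in $s$. Write $F_1\approx F_2$ if $F_1-F_2=O(T^{-c})$ for every $c$, locally uniformly in $s$.

*Step 1: the recurrence.* Let $\rho(X)$ be a smooth function equal to $1$ near $0$ and supported in $\|X\|<r$. Decompose the transform of $\varphi_\infty^T$ as
$$\rho(X)\,T^{n^2}\widehat\varphi_\infty(TX,u)+(1-\rho(X))\,T^{n^2}\widehat\varphi_\infty(TX,u).$$
Proposition 5.1.1 applies to the first summand. Every Schwartz seminorm of the second is $O(T^{-c})$ for every $c$. By Proposition 4.2.1(1),
$$(\mathsf S-\alpha)(\mathsf S-\beta)Q(\mathsf S)J\approx0\quad\text{on }\mathbb C .$$

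*Step 2: the two leading coefficients.* Put $V_+=(\mathsf S-\beta)Q(\mathsf S)J$. By Step 1, $(\mathsf S-1)(T^{-e_+}V_+)\approx0$. Summing a telescoping series shows that
$$L(T,s)=\lim_{j\to\infty}(p^jT)^{-e_+(s)}V_+(p^jT,s)$$
exists, is entire in $s$, and satisfies $V_+\approx T^{e_+}L$.

For $\sigma>2$, Proposition 4.1.2 gives $L=(\alpha-\beta)Q(\alpha)\eta(s)W(\varphi,s)$. By analytic continuation this holds for $\sigma>0$. Hence
$$V_+\approx(\alpha-\beta)Q(\alpha)\,\eta(s)W(\varphi,s)\,T^{e_+}\qquad(\sigma>0).$$

Now put $V_-=(\mathsf S-\alpha)Q(\mathsf S)J$. For $\sigma<-1$, Propositions 4.2.1(2) and 4.1.2 give $T^{-e_-(s)}I(\varphi^T,s)\to W(\varphi',1-s)$. The same argument yields
$$V_-\approx(\beta-\alpha)Q(\beta)\,\eta(s)W(\varphi',1-s)\,T^{e_-}\qquad(\sigma<1).$$

*Step 3: the remainder.* Let $R(T,s)$ be $I(\varphi^T,s)$ minus the two asserted main terms. It is holomorphic in the strip away from the excluded poles. Since $V_+-V_-=(\alpha-\beta)Q(\mathsf S)J$, Step 2 gives
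$$(\alpha-\beta)\,\eta\,Q(\mathsf S)R\approx0.$$
The zeros of $(\alpha-\beta)\eta$ are isolated and independent of $T$. By the maximum principle, $Q(\mathsf S)R\approx0$ on this domain. In particular $Q(\mathsf S)R=O(T^E)$ on $C$.

Suppose that $F$ is bounded on $[1,p]$ and that $(\mathsf S-\gamma)F=O(T^E)$, with $|\gamma|\leq p^{E'}$ for some $E'<E$. Then
$$\frac{|F(pT)|}{(pT)^E}\leq p^{E'-E}\,\frac{|F(T)|}{T^E}+O(1),$$
so $F=O(T^E)$. By Proposition 4.2.1(1), $R$ is bounded for $s\in C$ and $T$ in any bounded range. We can therefore remove the factors of $Q(\mathsf S)$ one at a time, and conclude that $R=O(T^E)$. $\square$

*Corollary* 5.2.2. Let $1/2\leq\sigma_0=\operatorname{Re}s_0<1$. Each Laurent coefficient at $s_0$ of $I(\varphi^T,s)$ differs from the corresponding coefficient of
$$W(\varphi,s)T^{e_+(s)}+W(\varphi',1-s)T^{e_-(s)}$$
by $O(T^{e_+(\sigma_0)-\sigma_0(n-2)+\varepsilon})$.

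*Proof.* Apply Theorem 5.2.1 on a sufficiently small circle about $s_0$. The exponent $E$ is supplied by Lemma 3.1.3 at $s_0$ and continuity. Now use Cauchy's formula. $\square$

## 6. Applications to number fields

In Section 6.1 we choose test functions and prove Theorem 1.4.2. In Section 6.2 we pass from polynomials to fields and prove Theorem 1.4.1.

### 6.1. The first moment.

*Example* 6.1.1. Let $\mathcal F$, $M$ and $h$ be as in Theorem 1.4.2, and fix $s_0$. Choose a nonnegative $b_0\in C_c^\infty(G(\mathbb R))$ such that
$$b(s)=\int b_0(g)|\det g|^s\,dg$$
is nonzero at $s_0$. Any nonzero $b_0$ supported close enough to the identity will do, and $b(s)>0$ for real $s$.

Using Example 2.1.2, define $\varphi_\infty(gx_f)=b_0(g)h(f)$, extended by zero outside $N^\circ(\mathbb R)$. For $\ell\mid M$, let $\varphi_\ell$ be the characteristic function of the set of $gx_f$ with $g\in U_\ell$ and $f$ in the closure of $\mathcal F$ in $\mathcal P(\mathbb Z_\ell)$. At all other primes take $\mathbf 1_p$.

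This test function is elliptic. By Example 2.2.4 and (4.1.1), only $f\in\mathcal F$ contribute, and for these
$$Z(f,\varphi^T,s)=b(s)\,T^{\nu s}\,h(f_T)\,\zeta_f^M(s). \tag{6.1.1}$$
Also
$$W(\varphi,s)=b(s)\,M^{-n}\Big(\int h\Big)\prod_{k=1}^n\zeta^M(ks). \tag{6.1.2}$$

*Proof of Theorem 1.4.2.* Take $\varphi$ as in Example 6.1.1 with $s_0=1/2$, and put $e=e_+(1/2)=n+\nu+\nu/2$. The functions $W(\varphi,s)$ and $W(\varphi',s)$ have at most simple poles at $1/2$, coming from $\zeta(2s)$. Call their residues $\varrho$ and $\varrho'$.

The sum of the two main terms in Corollary 5.2.2 has residue $(\varrho-\varrho')T^e$. But $I(\varphi^T,s)$ is holomorphic at $1/2$, and the error is $o(T^e)$. Hence $\varrho=\varrho'$. Comparing constant coefficients now gives
$$I(\varphi^T,\tfrac12)=T^e\Big(2\nu\varrho\log T+B_0+O\big(T^{-\frac{n-2}2+\varepsilon}\big)\Big) \tag{6.1.3}$$
for a constant $B_0$.

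The residue of $\zeta^M(2s)$ at $1/2$ is $\frac12\prod_{\ell\mid M}(1-1/\ell)$. By (6.1.2), $2\nu\varrho=b(1/2)A$. Divide (6.1.3) by $b(1/2)T^{\nu/2}$ and use (6.1.1). $\square$

### 6.2. From polynomials to fields.

*Lemma* 6.2.1. Fix a compact subset of $\mathcal P(\mathbb R)$, and let $T\geq1$. Given any $\mathcal N$ isomorphism classes of $S_n$-fields, the number of $f\in\mathcal P(\mathbb Z)$ with $f_T$ in this compact set and $\mathbb Q[z]/(f)$ in one of these classes is $O(T^n\mathcal N^{n/(n+2)})$.

*Proof.* For $a\in K$, let $\|a\|$ be the largest absolute value of a conjugate of $a$. Let $y(K)\geq1$ be the least value of $\|a\|$ on nonzero algebraic integers of trace zero.

A polynomial being counted is determined by a root $a\in\mathcal O_K$ with $\|a\|\ll T$. This root is determined by its trace together with the nonzero trace-zero integer $na-\operatorname{tr}a$. So $y(K)\ll T$ if $K$ occurs at all. The trace-zero integers are $y(K)$-separated in a normed real space of dimension $n-1$. Comparing volumes of balls shows that $K$ accounts for
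$$O\big(T\,(T/y(K))^{n-1}\big)$$
polynomials, uniformly in $K$.

An $S_n$-field has no subfield other than $\mathbb Q$ and itself, so every nonzero element of trace zero generates it. Counting minimal polynomials shows that the number of such fields with $y(K)\leq y$ is $O(y^{2+3+\dots+n})=O(y^{(n-1)(n+2)/2})$.

Order the given fields $K_i$ by increasing $y(K_i)$. Then $y(K_i)^{n-1}\gg i^{2/(n+2)}$, and the total number of polynomials is
$$\ll T^n\sum_{i\leq\mathcal N}i^{-2/(n+2)}\ll T^n\mathcal N^{n/(n+2)}.\qquad\square$$

*Proof of Theorem 1.4.1.* The functional equations of $\zeta$ and $\zeta_K$ preserve orders of vanishing in the open strip, and preserve signs on $(0,1)$. So we may assume $\sigma_0=\operatorname{Re}s_0\geq1/2$, and then $\theta=\sigma_0$.

*Step 1: the family.* At each prescribed prime $\ell$, write $E_\ell=\mathbb Q_\ell[z]/(f_\ell)$ with $f_\ell\in\mathcal P(\mathbb Z_\ell)$. By Krasner's lemma, every polynomial sufficiently close to $f_\ell$ defines the same algebra.

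At three further large primes, prescribe separable reductions with factorization types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. These force the Galois group to be doubly transitive and to contain a transposition, so it is $S_n$. The Chinese remainder theorem gives a residue class $\mathcal F$ satisfying all of these conditions.

Choose a nonzero $h\geq0$ supported on separable real polynomials, with the prescribed number of real roots if the place $\infty$ is specified. Let $\varphi$ be as in Example 6.1.1.

*Step 2: a large Taylor coefficient.* Let $m=\operatorname{ord}_{s_0}\zeta$, and let $I_m(T)$ be the coefficient of $(s-s_0)^m$ in $I(\varphi^T,s)$. We claim that there is $c>1$ such that every interval $[T_0,cT_0]$, with $T_0$ large, contains a $T$ for which
$$|I_m(T)|\gg T^{e_+(\sigma_0)},\qquad\text{and }I_0(T)<0\text{ if $s_0$ is real}. \tag{6.2.1}$$
Recall that $\zeta<0$ on $(0,1)$, so $m=0$ when $s_0$ is real. For $s_0=1/2$ the claim follows from (6.1.3), since $\varrho<0$.

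Suppose $s_0\neq1/2$. For $k\geq2$ we have $\operatorname{Re}(ks_0)\geq1$ and $ks_0\neq1$, so $\zeta^M(ks_0)$ is finite and nonzero. By (6.1.2), $W(\varphi,s)$ has order exactly $m$ at $s_0$. Let $w\neq0$ be its leading coefficient, which is negative if $s_0$ is real. Corollary 5.2.2 gives
$$I_m(T)=w\,T^{e_+(s_0)}+P(\log T)\,T^{e_-(s_0)}+o\big(T^{e_+(\sigma_0)}\big)$$
for some polynomial $P$.

If $\sigma_0>1/2$, the first term dominates. If $s_0=1/2+it$ with $t\neq0$, the two main terms together have absolute value
$$T^{e_+(1/2)}\,\big|w+P(\log T)\,T^{-2i\nu t}\big|.$$
When $P$ is nonconstant, the second factor tends to infinity. When $P$ is constant, that factor is periodic in $\log T$ and is at least $|w|$ somewhere in each period. This proves the claim.

*Step 3: counting.* Call $f\in\mathcal F$ *good* if $h(f_T)\neq0$ and the field $K=\mathbb Q[z]/(f)$ satisfies the required conclusion. This means $\zeta_K(s_0)<0$ if $s_0$ is real, and $\operatorname{ord}_{s_0}\zeta_K\leq m$ otherwise.

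By (6.1.1) and Lemma 2.2.5, a polynomial that is not good contributes a nonnegative amount to $I_0(T)$ in the real case. In the other case it contributes zero to $I_m(T)$. By Proposition 4.2.1(3) and Cauchy's estimate, every polynomial contributes $O(T^{\nu+\varepsilon})$. So for $T$ as in (6.2.1), the number of good polynomials is
$$\gg T^{e_+(\sigma_0)-\nu-\varepsilon}=T^{n+\nu\sigma_0-\varepsilon}.$$

By Lemma 6.2.1, they define $\gg T^{(\nu\sigma_0-\varepsilon)(n+2)/n}$ non-isomorphic fields. Each has $|\operatorname{disc}K|\leq|\operatorname{disc}f|\ll T^{2\nu}$. Given a large $D$, Step 2 lets us choose $T\gg D^{1/(2\nu)}$ small enough that all these discriminants are at most $D$. Since $\varepsilon$ is arbitrary, we obtain the exponent $\sigma_0(n+2)/(2n)-\varepsilon$ of the theorem. $\square$
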